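\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\Ms}{\mathsf M}
\newcommand{\Ls}{\mathsf L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\jet}{jet}

\begin{document}
\title{Signal systems beyond the square-root barrier and their applications to multiple access and radar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $A$ and every delay--Doppler zone of area at most $n^{1-\gamma}$, an explicit system of $n^{A}$ signals of length $n$ is constructed whose shifts over the zone have the restricted isometry property of order $n^{1/2+c\gamma^{3}/A^{2}}$. Thus more than $\sqrt n$ simultaneous transmissions can be separated stably, in the worst case, from a population of any polynomial size. The main ingredient is a system in which every interfering signal has correlation at most $n^{-1/4-1/300}$ with all but few members. This improves by a fixed power on what bounds for pairwise correlations can give. Finally, any $(p/30)^{2/3}$ time-frequency shifts of a split oscillator signal on $\F_p$ are proved to be linearly independent.
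\end{abstract}

\section{Introduction}

A \emph{signal} of length $n$ is a complex function on $\Z/n\Z$. Put $\e(x)=e^{2\pi ix}$. A propagation path acts on a signal by a delay $\Ls_\tau\varphi(t)=\varphi(t-\tau)$ and a Doppler shift $\Ms_w\varphi(t)=\e(wt/n)\varphi(t)$. If user $i$ owns the signal $\varphi_i$, a receiver observes
\begin{equation*}
\Phi a=\sum_{i,\tau,w}a_{i,\tau,w}\,\Ms_w\Ls_\tau\varphi_i ,
\end{equation*}
where $a$ has one nonzero entry for each active path. One wants many users, and one wants to recover $a$ when many paths are active.

Gurevich, Hadani and Sochen \cite{GHS} constructed, for prime $n=p$, the \emph{oscillator system}: about $p^3$ signals whose shifts have pairwise correlations $O(p^{-1/2})$. They deduced that about $\sqrt p$ users can be active at once. This is as far as pairwise correlations go. Indeed, for unit signals whose shifts have correlations at most $\mu$, they give
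\begin{equation}\label{coh}
\bigl|\,\|\Phi a\|_2^2-\|a\|_2^2\,\bigr|\le\mu\|a\|_1^2 ,
\end{equation}
and by the Welch bound $\mu$ is at least of order $n^{-1/2}$.

What the receiver needs is the \emph{restricted isometry property} (RIP) of order $k$ \cite{CT}: the left side of (\ref{coh}) should be at most a small multiple of $\|a\|_2^2$ whenever $a$ has at most $k$ nonzero entries. Random signals have this property far beyond $k=\sqrt n$ \cite{PRT,KMR}, and deterministic systems have it for most supports \cite{GH,HS}. Explicit constructions that work for all supports are scarce. Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK} reached $k=n^{1/2+\varepsilon_0}$, see also \cite{FKS}, and K\"ummerle and Mixon \cite{KM} recently reached $k=n^{2/3-o(1)}$. These constructions have at most $n^{1+c}$ vectors for a small $c$, and they are not systems of time-frequency shifts. For shifts of the Legendre symbol there is a partial result of Lin \cite{Lin}.

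In this paper we pass the barrier for populations of any polynomial size, in the presence of delay and Doppler. The letters $C,c$ denote positive absolute constants, which may change from one occurrence to the next.

\begin{theorem}[Restricted isometry]\label{main}
Let $A\ge1$, $0<\gamma\le\frac12$, $n\ge\exp((A/\gamma)^C)$ and $\varepsilon=c\gamma^3/A^2$. Let $T,W$ be positive integers with $TW\le n^{1-\gamma}$. One can compute deterministically, in time $n^{(A/\gamma)^C}$, a system of $\lceil n^A\rceil$ unit signals of length $n$ such that, for all coefficients $a$ supported on $0\le\tau<T$, $0\le w<W$,
\begin{equation*}
\bigl|\,\|\Phi a\|_2^2-\|a\|_2^2\,\bigr|\le n^{-1/2-\varepsilon}\|a\|_1^2+n^{-\varepsilon}\|a\|_2^2 .
\end{equation*}
In particular, the shifts have the RIP of order $n^{1/2+\varepsilon/2}$ with constant $2n^{-\varepsilon/2}$.
\end{theorem}

Since $\varepsilon$ is polynomial in $1/A$, the exponent $A$ may grow with $n$. For fixed $\gamma$ and $A=(\log n)^c$ one obtains, in quasi-polynomial time, superpolynomially many users and order $\sqrt n\exp(\sqrt{\log n})$.

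The proof rests on a second result, in which the gain does not depend on $A$ at all.

\begin{theorem}[Jamming]\label{jam}
Let $A\ge1$ and $n\ge\exp((2A)^C)$. One can compute deterministically, in time $n^{(2A)^C}$, a system of $\lceil n^A\rceil$ unit signals of length $n$ with the following property. For every unit signal $v$, all but $n^{CA^{3/5}}$ members $\varphi$ of the system satisfy
\begin{equation*}
|\ip{v}{\Ms_w\Ls_\tau\varphi}|\le n^{-1/4-1/300}\qquad\text{for all }\tau,w\in\Z/n\Z .
\end{equation*}
\end{theorem}

For the oscillator signals themselves we prove, by a different argument, an exact statement on the whole time-frequency plane.

\begin{theorem}[Independence]\label{spark}
Let $\varphi$ belong to the split oscillator system on $\F_p$. Any $k\le(p/30)^{2/3}$ of the signals $\Ms_w\Ls_\tau\varphi$, $(\tau,w)\in\F_p^2$, are linearly independent.
\end{theorem}

\begin{remark}
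These results fall short of the ideal in several ways. The exponent $\varepsilon$ is small, and the algorithm is not practical. The signals of Theorem \ref{main} are pulse trains, so they lack the low peak power and the Fourier invariance of \cite{GHS}. Theorem \ref{spark} gives no stability under noise; independence of any $p$ shifts is known for generic and for specially designed signals \cite{LPW,Ma}. We do not obtain the RIP beyond $\sqrt n$ on the whole time-frequency plane.
\end{remark}

\subsection{Model example (polynomial pulse trains)}

Let $n=Q^2$ with $Q$ prime. To every polynomial of bounded degree over $\F_Q$ attach the normalized indicator function of its graph \cite{De}. Two graphs share $O(1)$ points, so correlations are $O(n^{-1/2})$. A fraction $1/Q$ of the graphs pass through any given point. The sum of $k$ of these signals has energy at least $k^2/Q$, so the RIP fails once $k$ is much larger than $\sqrt n$. Moreover, the delta function at that point has correlation $n^{-1/4}$ with all of them. Hence neither Theorem \ref{main} nor Theorem \ref{jam} follows from a correlation bound.

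\subsection{The new system}

We keep the pulse trains, but every pulse now carries a short vector. Signals which meet at a point are told apart by these vectors. The short vector has two important tensor factors.

\subsubsection{The thinning factor}
It lies in a product of symmetric squares. On well spread sets of labels its inner products are smaller, in average absolute value, than the inverse square root of its dimension. That uneven inner products can help the RIP is the idea of \cite{KM}. Tensor products of small configurations were used to produce nearly orthogonal vectors by Alon and Szegedy \cite{AS}.

\subsubsection{The core factor}
A set of users may fail to be well spread, but only on a small part of the coordinates. There we use the vectors of Theorem \ref{jam}, which are product vectors scrambled by sign matrices. For most scramblers, a given $v$ is far from \emph{all} product vectors at once. We certify this by the replica matrices used for random tensors by Wein, El Alaoui and Moore \cite{WEM} and by Hastings \cite{Ha}. The certificate needs few random bits, and these can be drawn from the label of the signal itself.

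\subsection{Applications}

\subsubsection{Multiple access}
Let the receiver observe $\Phi a+z$ with $\|z\|_2\le\sigma$. By Theorem \ref{main} and \cite{Ca}, minimizing $\|\hat a\|_1$ among the vectors that fit the observation to within $\sigma$ gives $\|\hat a-a\|_2\le C\sigma$, for every $a$ with at most $\frac12n^{1/2+\varepsilon/2}$ nonzero entries. The active users, their paths and their powers are arbitrary and unknown to the receiver.

\subsubsection{Radar}
Read $i$ as the index of a transmitter and $a_{i,\tau,w}$ as the reflectivity of a target. The same statement then recovers every scene with that many echoes in the zone. In a jamming scenario, Theorem \ref{jam} limits the number of waveforms that one jamming signal can disturb.

\subsection{Structure of the paper}

Section \ref{prelim} collects the tools. Section \ref{factors} states the properties of the two factors and proves those of the core factor. Section \ref{system} assembles the signals and proves Theorems \ref{main} and \ref{jam}. Section \ref{osc} proves Theorem \ref{spark}. Appendix \ref{tech} contains the proofs of the technical statements, and Appendix \ref{algo} summarizes the algorithm.

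\section{Preliminaries from probability and pseudorandomness}\label{prelim}

\subsection{Moment inequalities}

We use three standard facts.
\begin{enumerate}
\item \emph{Bonami} \cite{OD}. A polynomial $f$ of degree $j$ in independent signs satisfies $\|f\|_\rho\le(\rho-1)^{j/2}\|f\|_2$ for $\rho\ge2$, and $\|f\|_2\le e^j\|f\|_1$.
\item \emph{Noncommutative Khintchine} \cite{Bu}. Let $A_i$ be $M\times M$ matrices with $\|\sum A_iA_i^*\|,\|\sum A_i^*A_i\|\le\sigma^2$, and let $X=\sum g_iA_i$ with independent real standard Gaussians, or signs, $g_i$. Then $\E\tr(XX^*)^h\le M(2h\sigma^2)^h$.
\item \emph{Bernstein} \cite{BLM}. If $X_1,\dots,X_q$ are independent and centered, $\E|X_i|^2\le1$ and $|X_i|\le B$, then $\|q^{-1/2}\sum X_i\|_{2h}\le C(\sqrt h+hB/\sqrt q)$.
\end{enumerate}

\subsection{Condensers}

For a prime $r$ and $f\in\F_r[X]$ put $\jet_\nu(f,s)=(f(s),f'(s),\dots,f^{(\nu-1)}(s))\in\F_r^\nu$. The next lemma is a weak form of a theorem of Kalev and Ta-Shma \cite{KT}, which builds on \cite{GUV}. A proof is included in Appendix \ref{tech}.

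\begin{lemma}\label{jets}
Let $0<\theta<1$ and $r^{\theta/2}>\kappa\nu$. For $s\in\F_r$ let $X_s\subset\F_r^\nu$ have at most $r^{(1-\theta)\nu}$ elements. Then all but $r^{\nu+2}$ polynomials $f$ of degree less than $\kappa$ satisfy
\begin{equation*}
\#\{s:\jet_\nu(f,s)\in X_s\}\le\kappa\nu\,r^{1-\theta/2}.
\end{equation*}
\end{lemma}

We also use the condenser with a seed of constant length due to Raz \cite{Ra}, which builds on \cite{BKSSW}; see also \cite{Li}. For every $\alpha>0$ there are constants $G$ and $\alpha'>0$ and, for all large $l$, maps $c_1,\dots,c_G:\{0,1\}^l\to\{0,1\}^{l'}$ with $\alpha'l\le l'\le l$, computable in polynomial time, with the following property. If $s$ has min-entropy at least $\alpha l$ and $g$ is uniform and independent of $s$, then $c_g(s)$ is within statistical distance $\alpha$ of a distribution of min-entropy $(1-\alpha)l'$.

Fix $\eta=1/1200$ and $\alpha=\eta/100$. Then $G$ and $\alpha'$ are absolute constants.

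\begin{lemma}\label{raz}
Let $l$ be large and let $B_1,\dots,B_G\subset\{0,1\}^{l'}$ have at most $2^{(1-\eta/50)l'}$ elements each. Then all but $2^{l/100}$ strings $s$ have $c_g(s)\in B_g$ for at most $\eta G$ indices $g$.
\end{lemma}

Indeed, otherwise take $s$ uniform among the exceptions. The probability that $c_g(s)$ lies in $B_1\cup\dots\cup B_G$ then exceeds $\eta$, while it is at most $\alpha+G2^{-\eta l'/100}$.

\subsection{Conventions}

Throughout, $\lambda$ is an integer exceeding a large absolute constant, and $J$ is a multiple of $G$ exceeding a large absolute power of $\lambda$. Put
\begin{equation*}
q=\lambda^{15},\qquad R=\lambda^3,\qquad m=q^{2J}=\lambda^{30J},\qquad L=2^l\in[\lambda^{5J},2\lambda^{5J}).
\end{equation*}
A \emph{label} is an integer $0\le\ell<m^{\lambda^5}$. We write $X\ll Y$ or $X=O(Y)$ when $|X|\le\exp(\lambda^C)Y$. Since $J$ is large, such factors are negligible compared with $m^{1/\lambda}$. The \emph{digit polynomial} of an integer over a field with $r$ elements has the digits of the integer in base $r$ as its coefficients.

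\section{The two factors}\label{factors}

\begin{proposition}[Core factor]\label{core}
One can compute, in time $m^{\lambda^C}$, unit vectors $\psi(\ell)\in\C^{Lm}$ indexed by the labels and a function $\Lambda:\Z\to[1,\infty)$ such that the following hold with $K=m^{C\lambda^3}$.
\begin{enumerate}
\item For every unit vector $v$, all but $K$ labels satisfy $|\ip v{\psi(\ell)}|^2\le\lambda^{-J/4}(Lm)^{-1/2}$.
\item For $\ell\ne\ell'$ we have $|\ip{\psi(\ell)}{\psi(\ell')}|\le m^{2/\lambda}(Lm)^{-1/2}\bigl(1+L^{-1/2}\Lambda(\ell-\ell')\bigr)$.
\item For every function $\mu\ge0$ on the labels,
\begin{equation}\label{avg}
\sum_{\ell,\ell'}\mu(\ell)\mu(\ell')\Lambda(\ell-\ell')\le\lambda^{2.1J}\|\mu\|_1^2+m^{2R}\|\mu\|_2^2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proposition}[Thinning factor]\label{thin}
Let $P\ge2$ be even, $q_1=(100P)^2$ and $\theta=1/(200\ln q_1)$. Let $\nu,J_1\ge1$ and $I=\nu J_1$, and let $r$ be a prime in $[q_1^{3PJ_1},2q_1^{3PJ_1}]$. There are explicit unit vectors $\xi(u)\in\C^{d_1}$, $u\in\F_r^\nu$, with $d_1\le q_1^{2I}$, such that $\ip{\xi(u)}{\xi(u')}$ depends only on $u-u'$ and
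\begin{equation*}
\sum_{u,u'}\mu(u)\mu(u')\,|\ip{\xi(u)}{\xi(u')}|\le0.8^I\,d_1^{-1/2}M^2
\end{equation*}
whenever $\mu\ge0$, $\|\mu\|_1\le M$ and $\|\mu\|_\infty\le Mr^{-(1-\theta)\nu}$.
\end{proposition}

Proposition \ref{thin} is proved in Appendix \ref{tech}. In the rest of this section we deduce Proposition \ref{core} from three lemmas, whose proofs are also given there.

\subsection{Product vectors}

Given real frequencies $\vartheta_{j,k}$, $1\le j\le J$, $1\le k\le q$, put
\begin{equation*}
\omega_j(\ell)=q^{-1/2}\bigl(\e(\vartheta_{j,k}\ell)\bigr)_{k\le q},\qquad
\phi(\ell)=\bigotimes_{j\le J}\bigl(\omega_j(\ell)\otimes\overline{\omega_j(\ell)}\bigr)\in\C^m,
\end{equation*}
\begin{equation*}
S_j(x)=q^{-1/2}\sum_{k\le q}\e(\vartheta_{j,k}x),\qquad\Lambda(x)=\prod_{j\le J}\bigl(1+|S_j(x)|^2\bigr).
\end{equation*}
Then
\begin{equation}\label{gram}
0\le\ip{\phi(\ell)}{\phi(\ell')}=m^{-1/2}\prod_j|S_j(\ell-\ell')|^2\le m^{-1/2}\Lambda(\ell-\ell').
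\end{equation}

\begin{lemma}\label{freq}
Frequencies for which (\ref{avg}) holds can be computed in time $m^{\lambda^C}$.
\end{lemma}

Fix such frequencies. For every $u\in\C^m$, all but $m^{2R}$ labels satisfy
\begin{equation}\label{worst}
|\ip u{\phi(\ell)}|^2\le2\lambda^{2.1J}m^{-1/2}\|u\|^2 .
\end{equation}
To see this, let $S$ be the set of exceptions, assumed nonempty. We have $(\sum_{\ell\in S}|\ip u{\phi(\ell)}|)^2\le\|u\|^2\sum_{\ell,\ell'\in S}\ip{\phi(\ell)}{\phi(\ell')}$. By (\ref{avg}) and (\ref{gram}) this gives $2\lambda^{2.1J}|S|^2\le\lambda^{2.1J}|S|^2+m^{2R}|S|$, as required.

\subsection{Scramblers}

Split the $J$ tensor factors into $G$ equal groups. Thus $\C^m=(\C^d)^{\otimes G}$ with $d=m^{1/G}$, and $\phi=\phi_1\otimes\dots\otimes\phi_G$. A \emph{scrambler} is a $d\times d$ matrix with entries $\pm d^{-1/2}$. Put $h=R/\eta$.

\begin{lemma}[Certificate]\label{cert}
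For every unit $v\in\C^m$ there is a function $\Gamma_v\ge0$ of $G$ scramblers $Z_1,\dots,Z_G$, polynomial of degree at most $2h$ in the entries of each, such that
\begin{equation*}
|\ip v{(Z_1\otimes\dots\otimes Z_G)\phi(\ell)}|^{2h}\le\Gamma_v(Z_1,\dots,Z_G)\qquad\text{for all }\ell ,
\end{equation*}
and such that $(\E\,\Gamma_v)^{1/h}\ll m^{-1/2+\eta/2}(2/R)^J$ for independent uniform scramblers.
\end{lemma}

Next we attach scramblers to labels. Let $r_0$ be a prime in $[2^{l'},2^{l'+1}]$, and regard $\{0,1\}^{l'}$ as a subset of $\F_{r_0}$. Let $\nu_1$ be least with $r_0^{\nu_1}\ge m^{100h}$, let $\nu_g=(200/\eta)\nu_{g-1}$, and put $Y_g=\F_{r_0}^{\nu_g}$. Blocks of geometrically growing length are a familiar device in randomness extraction \cite{NZ}. Here they give
\begin{equation}\label{blocks}
L^2\prod_{g'<g}|Y_{g'}|\le|Y_g|^{\eta/50},\qquad|Y_G|\le m^{CR}.
\end{equation}
For a label $\ell$ and a \emph{seed} $s\in\{0,1\}^l=\F_L$, let $y_0(\ell,s)\in\F_L$ be the value at $s$ of the digit polynomial of $\ell$ over $\F_L$. For $1\le g\le G$, let $y_g(\ell,s)=\jet_{\nu_g}(f,c_g(s))\in Y_g$, where $f$ is the digit polynomial of $\ell$ over $\F_{r_0}$. Given tables of scramblers $Z_g(y_0,y)$, for $y_0\in\F_L$ and $y\in Y_g$, and of signs $\sigma(\ell,s)$, define
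\begin{equation*}
\tilde\psi(\ell)=L^{-1/2}\bigoplus_s\sigma(\ell,s)\,Z(\ell,s)\phi(\ell),\qquad
Z(\ell,s)=\bigotimes_gZ_g\bigl(y_0(\ell,s),y_g(\ell,s)\bigr).
\end{equation*}
Put $\rho_g=\lfloor\ln|Y_g|/(6h\ln d)\rfloor$. Then $2\le\rho_g\le C$ and $|Y_g|^{1/12}\le d^{h\rho_g}\le|Y_g|^{1/6}$.

\begin{lemma}\label{tables}
Tables with the following properties can be computed in time $m^{\lambda^C}$.
\begin{enumerate}
\item[(a)] Every $Z_g(y_0,y)$ has operator norm at most $m^{1/\lambda}$.
\item[(b)] For all $g,y_0$ and every nonempty set of at most $2h\rho_g$ matrix positions, the product of the signs of $Z_g(y_0,y)$ in these positions has mean over $y\in Y_g$ at most $|Y_g|^{-1/3}$ in absolute value.
\item[(c)] $\|\tilde\psi(\ell)\|^2\ge\frac12$ for every $\ell$.
\item[(d)] $|\ip{\tilde\psi(\ell)}{\tilde\psi(\ell')}|\le m^{1/\lambda}(Lm)^{-1/2}(1+L^{-1/2}\Lambda(\ell-\ell'))$ for $\ell\ne\ell'$.
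\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition \ref{core}}

Put $\psi=\tilde\psi/\|\tilde\psi\|$. Properties 2 and 3 follow from Lemmas \ref{tables} and \ref{freq}. For Property 1, write $v=\bigoplus_sb_sv_s$ with unit vectors $v_s\in\C^m$ and $\sum|b_s|^2=1$. By Cauchy--Schwarz and (c),
\begin{equation}\label{seeds}
|\ip v{\psi(\ell)}|^2\le\frac2L\sum_s|\ip{v_s}{Z(\ell,s)\phi(\ell)}|^2 .
\end{equation}

\subsubsection{A bound for every seed}
Apply (\ref{worst}) to $u=(\bigotimes_gZ_g(y_0,y_g))^*v_s$ for every choice of $s,y_0,\dots,y_G$. By (\ref{blocks}) this discards at most $m^{CR}$ labels. For the remaining labels, (a) shows that every term of the sum in (\ref{seeds}) is at most
\begin{equation}\label{bad}
2m^{2G/\lambda}\lambda^{2.1J}m^{-1/2}.
\end{equation}

\subsubsection{One scrambler at a time}
Let $f\ge0$ be a polynomial of degree at most $2h$ in the signs of one scrambler. It has at most $(d^2+1)^{2h}$ Walsh coefficients. By Bonami's inequalities their absolute values sum to $O(d^{2h}\E f)$, and $\E f^{\rho_g}\ll(\E f)^{\rho_g}$. In particular,
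\begin{equation}\label{sup}
\max f\ll d^{2h}\,\E f .
\end{equation}
Expanding $f^{\rho_g}$ and using (b), we get
\begin{equation*}
\frac1{|Y_g|}\sum_{y\in Y_g}f(Z_g(y_0,y))^{\rho_g}\ll(\E f)^{\rho_g}\bigl(1+|Y_g|^{-1/3}d^{2h\rho_g}\bigr)\ll(\E f)^{\rho_g}.
\end{equation*}
By Markov's inequality, $f(Z_g(y_0,y))>d^{\eta h}\E f$ for only $O(|Y_g|^{1-\eta/12})$ values of $y$.

For each choice of $s,y_0,\dots,y_{g-1}$, apply this to the function of $Z_g$ obtained from $\Gamma_{v_s}$ by substituting $Z_{g'}(y_0,y_{g'})$ for $g'<g$ and averaging over uniform $Z_{g'}$ for $g'>g$. Let $X_g\subset Y_g$ be the union of the resulting exceptional sets. By (\ref{blocks}), $|X_g|\le|Y_g|^{1-\eta/20}$.

Call $s$ \emph{good} for $\ell$ if $y_g(\ell,s)\in X_g$ for at most $\eta G$ indices $g$. Substitute the scramblers of $Z(\ell,s)$ into $\Gamma_{v_s}$ one after another. A step with $y_g\notin X_g$ multiplies the conditional expectation by at most $d^{\eta h}$. Any other step multiplies it by $O(d^{2h})$, by (\ref{sup}). So for good $s$ the final value is $O(m^{3\eta h}\E\,\Gamma_{v_s})$. Since $m^{4\eta}=\lambda^{J/10}$, Lemma \ref{cert} gives
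\begin{equation}\label{good}
|\ip{v_s}{Z(\ell,s)\phi(\ell)}|^2\le m^{-1/2+4\eta}(2/R)^J\le\lambda^{-2.8J}m^{-1/2}.
\end{equation}

\subsubsection{Most seeds are good}
Apply Lemma \ref{jets} over $\F_{r_0}$, with all the sets equal to $X_g$, for each $g$. After discarding another $m^{CR}$ labels, the digit polynomial $f$ of $\ell$ has the property that each set $B_g=\{z:\jet_{\nu_g}(f,z)\in X_g\}$ has $O(r_0^{1-\eta/40})$ elements. By Lemma \ref{raz}, all but $L^{1/100}$ seeds are good for $\ell$. Now (\ref{seeds}), (\ref{bad}) and (\ref{good}) give
\begin{equation*}
|\ip v{\psi(\ell)}|^2\ll m^{-1/2}\bigl(\lambda^{-2.8J}+m^{2G/\lambda}\lambda^{(2.1-4.95)J}\bigr)\ll\lambda^{-0.3J}(Lm)^{-1/2}.
\end{equation*}
This proves Property 1.

\section{The signal systems}\label{system}

\subsection{Proof of Theorem \ref{jam}}

Take $\lambda=\lceil CA^{1/5}\rceil$, and take $J$ maximal with $Lm\le n$. Then $n\ll Lm\ll\lambda^{35J}$, and there are at least $\lceil n^A\rceil$ labels. Pad the vectors $\psi(\ell)$ with zeros to length $n$. The bound in Property 1 is $O(n^{-1/2-1/140})$, hence at most $n^{-1/2-1/150}$. Apply it to the $n^2$ vectors $(\Ms_w\Ls_\tau)^*v$, restricted to the first $Lm$ coordinates. There are at most $n^2K\le n^{CA^{3/5}}$ exceptional labels.

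\subsection{Construction for Theorem \ref{main}}

The Fourier transform exchanges delays and Doppler shifts, up to signs and phases. Translating the zone only applies a unitary operator and changes the phases of the coefficients. So we may assume $W\le T$, and hence $W\le n^{(1-\gamma)/2}$.

\subsubsection{Parameters}
Take $\lambda=\lceil C(A/\gamma)^{3/5}\rceil$ and $P=2\lceil\lambda^3\ln^3\lambda\rceil$, and take $J$ maximal with $m^P\le n^{\gamma/20}$. The hypothesis on $n$ makes $J$ as large as required and gives $m^P\ge n^{\gamma/21}$. By the choice of $\lambda$, all integers in $[0,n^{A+2}]$ are labels. Apply Proposition \ref{thin} with
\begin{equation*}
\nu=\lceil2/\theta\rceil,\qquad J_1=\lfloor J\ln\lambda/(20\nu\ln q_1)\rfloor ,
\end{equation*}
and put
\begin{equation*}
D=r^2d_1Lm,\qquad\delta=\lambda^{-J/10},\qquad\beta=m^{2/\lambda}\,0.8^I .
\end{equation*}
Since $q_1\le\lambda^7$, both $\nu$ and $1/\theta$ are at most $C\ln\lambda$, and $I\ge cJ$. Also $q_1^{2I}\le1/\delta$, $\ln r\ge P\ln m/(400\nu)$ and $r^\nu\le m^{P/100}$. It follows that
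\begin{equation}\label{par}
d_1\le\delta^{-1},\qquad r^{\theta/4}\ge Km,\qquad\max(D,\,r^{\nu+2},\,m^{2R})\le n^{\gamma/20},\qquad n^{-\gamma/20}\le\delta\le\beta\le e^{-cJ}\le n^{-2\varepsilon}.
\end{equation}
The last inequality uses $J\ge\gamma\ln n/(630P\ln\lambda)$ and $P\ln\lambda\le C(A/\gamma)^2$.

\subsubsection{The short vectors}
Let $f_\ell$ be the digit polynomial of $\ell$ over $\F_r$. Its degree is less than some $\kappa\le\lambda^C$. With $e_s$ the standard basis of $\C^r$, define the unit vector
\begin{equation*}
\Psi(\ell)=r^{-1/2}\sum_{s\in\F_r}e_s\otimes e_{f_\ell(s)}\otimes\xi\bigl(\jet_\nu(f_\ell,s)\bigr)\otimes\psi(\ell)\in\C^D .
\end{equation*}

\subsubsection{The pulses}
Choose a prime $Q$ with $n/400\le Q^2D\le n/100$, and put $k_0=\lceil4A\rceil+3$. Give the users $i=1,\dots,\lceil n^A\rceil$ distinct monic polynomials $g_i\in\F_Q[X]$ of degree $k_0$, with no constant term and no term of degree $k_0-1$. Read their values in $[0,Q)$, and put $t_{i,j}=jQ+g_i(j)$ for $0\le j<Q$.

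Put $W'=\lceil Wn^{\gamma/10}\rceil$. Then $W'/Q\le n^{-\gamma/3}$ and $TW'\le Q^2$. The $j$th pulse belongs to the \emph{segment} $b(j)=\lfloor jW'/Q\rfloor$. Each segment $b$ contains an interval of $Q/W'+O(1)$ indices $j$; let $j_b$ be the first. Put $Y=\lfloor3Q^2/W'\rfloor$. A \emph{cell} is a pair $(b,y)$ with $0\le y-Qj_b<Y$. To this cell we assign the $D$ times
\begin{equation*}
\lfloor bn/W'\rfloor+uY+(y-Qj_b),\qquad0\le u<D .
\end{equation*}
These times are all distinct, since $DY<\lfloor n/W'\rfloor$.

The unit signal $\varphi_i$ carries the vector $Q^{-1/2}\Psi(iQ^2+t_{i,j})$ in the cell $(b(j),t_{i,j})$, for each $j$, and vanishes elsewhere. A delay $0\le\tau<T$ moves this vector to the cell $(b(j),t_{i,j}+\tau)$.

Encode the pair $(i,\tau)$ by the label $x=iQ^2-\tau$. If $x$ occupies the cell $(b,y)$, then it carries the vector $Q^{-1/2}\Psi(x+y)$ there.

\emph{Two distinct $x,x'$ share at most $2k_0$ cells.} Indeed, $t_{i,j}+\tau=t_{i',j'}+\tau'$ allows at most two values of $j_0=j-j'$, and it implies $g_i(j)-g_{i'}(j-j_0)\equiv\tau'-\tau\pmod Q$. The polynomial $g_i(X)-g_{i'}(X-j_0)$ is constant only if $j_0=0$ and $i=i'$, in which case $\tau=\tau'$.

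\subsection{Proof of Theorem \ref{main}}

We first replace the Doppler factor on segment $b$ by the constant $\e(wb/W')$. Let $V(a)$ be the resulting version of $\Phi a$. Its component in the cell $(b,y)$ is $\sum_xA_x(b)\Psi(x+y)$, where the sum is over the $x$ occupying that cell and
\begin{equation*}
A_x(b)=Q^{-1/2}\sum_wa_{x,w}\,\e(wb/W').
\end{equation*}
Put $\mu(x)=\sum_w|a_{x,w}|$. Then $\|\mu\|_1=\|a\|_1$ and $\|\mu\|_2^2\le W\|a\|_2^2$. By the triangle inequality and Parseval's identity,
\begin{equation}\label{amp}
|A_x(b)|\le Q^{-1/2}\mu(x),\qquad\sum_{j<Q}|A_x(b(j))|^2=(1+O(\delta))\sum_w|a_{x,w}|^2 .
\end{equation}
Write $\mathcal E=\beta n^{-1/2}\|a\|_1^2+\delta\|a\|_2^2$. Our aim is
\begin{equation}\label{goal}
\|V(a)\|^2=\|a\|_2^2+O(\mathcal E).
\end{equation}
We shall often use that $Qr(d_1Lm)^{1/2}=Q\sqrt D\ge\sqrt n/20$.

\subsubsection{Decomposition}
Let $\mathcal C$ be the set of the $2^\kappa$ polynomials of degree less than $\kappa$ with coefficients $0,1$. Addition with carries shows that
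\begin{equation*}
F_{x,y}:=f_{x+y}-f_y\in f_x+\mathcal C .
\end{equation*}
Within one cell, distinct $x$ give distinct $F_{x,y}$, and $f_{x+y}-f_{x'+y}=F_{x,y}-F_{x',y}$. Define a weight on polynomials by $\pi(F)=\sum_{x:F\in f_x+\mathcal C}\mu(x)$. Then $\|\pi\|_1\ll\|\mu\|_1$ and $\|\pi\|_2\ll\|\mu\|_2$.

For $s\in\F_r$ let $\pi_s$ be the image of $\pi$ under $F\mapsto\jet_\nu(F,s)$, and put
\begin{equation*}
X_s=\{u\in\F_r^\nu:\pi_s(u)>\|\pi\|_1\,r^{-1-(1-\theta)\nu}\}.
\end{equation*}
Then $|X_s|\le r^{(1-\theta/2)\nu}$. By Lemma \ref{jets}, all but $r^{\nu+2}$ polynomials $F$ have $\jet_\nu(F,s)\in X_s$ for only a fraction $O(r^{-\theta/4})$ of the $s$. Call $x$ \emph{exceptional} if $f_x+\mathcal C$ contains one of the excluded polynomials. There are $O(r^{\nu+2})$ exceptional $x$.

The vector $V(a)$ is a sum of terms indexed by a label $x$, a cell $(b,y)$ which it occupies, and an element $s\in\F_r$. If $x$ is not exceptional, call the term \emph{heavy} when $\jet_\nu(F_{x,y},s)\in X_s$ and \emph{light} otherwise. Accordingly, write
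\begin{equation*}
V(a)=V_{\rm exc}+V_{\rm heavy}+V_{\rm light}.
\end{equation*}

\subsubsection{Exceptional terms}
In the expansion of $\|V(a)\|^2$, consider the pairs $x\ne x'$ of which at least one is exceptional. By (\ref{amp}) and the bound on shared cells, they contribute
\begin{equation}\label{exc}
\ll Q^{-1}(r^{\nu+2}W)^{1/2}\|a\|_2\|a\|_1\le\delta\|a\|_2^2+\frac{r^{\nu+2}W}{\delta Q^2}\|a\|_1^2\ll\mathcal E ,
\end{equation}
where the last step uses (\ref{par}).

\subsubsection{Heavy terms}
By duality, Property 1 of Proposition \ref{core} gives
\begin{equation*}
\Bigl\|\sum_\ell z_\ell\psi(\ell)\Bigr\|^2\le2\lambda^{-J/4}(Lm)^{-1/2}\|z\|_1^2+2K\|z\|_2^2
\end{equation*}
for all scalars $z_\ell$. The same bound holds for $\sum z_\ell\,\xi_\ell\otimes\psi(\ell)$ with any unit vectors $\xi_\ell$: apply it to each coordinate of the first factor and use Minkowski's inequality.

Apply this separately for each cell, each $s$ and each value of $f_{x+y}(s)$, and add up. Two distinct $x$ share $O(1)$ cells, and in each of these their polynomials agree at fewer than $\kappa$ points $s$. A non-exceptional $x$ is heavy in a given cell for a fraction $O(r^{-\theta/4})$ of the $s$. Hence, by (\ref{amp}) and (\ref{par}),
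\begin{equation}\label{heavy}
\|V_{\rm heavy}\|^2\ll\frac{\lambda^{-J/4}}{Qr\sqrt{Lm}}\|a\|_1^2+Kr^{-\theta/4}\|a\|_2^2
\ll\delta^2\bigl(n^{-1/2}\|a\|_1^2+\|a\|_2^2\bigr)\le\delta\,\mathcal E .
\end{equation}

\subsubsection{Light terms}
By (\ref{amp}), the pairs $x=x'$ contribute $(1+O(\delta))\sum|a_{x,w}|^2$ to $\|V_{\rm light}\|^2$, the sum being over non-exceptional $x$. We bound the pairs $x\ne x'$ in absolute value, and treat separately the two summands in Property 2 of Proposition \ref{core}.

For the summand containing $\Lambda$, bound the inner products of the vectors $\xi$ by $1$. In a common cell the two labels differ by $x-x'$. So (\ref{avg}) and (\ref{par}) bound this part by a multiple of
\begin{equation*}
\frac{m^{2/\lambda}L^{-1/2}}{Qr\sqrt{Lm}}\sum_{x,x'}\mu(x)\mu(x')\Lambda(x-x')
\ll\frac{m^{2/\lambda}d_1^{1/2}\lambda^{-0.4J}}{\sqrt n}\|a\|_1^2+\frac{m^{2R}W}Q\|a\|_2^2\ll\mathcal E .
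\end{equation*}

For the other summand, let $\pi_{s,z}$ be the restriction of $\pi_s$ to those $u\notin X_s$ whose first coordinate is $z$. Jets are linear in the polynomial, and the inner products of the $\xi(u)$ depend only on differences. Therefore this part is
\begin{equation*}
\ll\frac{m^{2/\lambda}}{Qr\sqrt{Lm}}\sum_{s,z}\sum_{u,u'}\pi_{s,z}(u)\pi_{s,z}(u')\,|\ip{\xi(u)}{\xi(u')}| .
\end{equation*}
By the definition of $X_s$, Proposition \ref{thin} applies to $\pi_{s,z}$ with $M_{s,z}=\|\pi_{s,z}\|_1+\|\pi\|_1/r$. Distinct polynomials agree at fewer than $\kappa$ points, so
\begin{equation*}
\sum_{s,z}M_{s,z}^2\le2(\kappa+1)\|\pi\|_1^2+2r\|\pi\|_2^2 .
\end{equation*}
Thus this part is $\ll\beta n^{-1/2}\|a\|_1^2+(W/Q)\|a\|_2^2\ll\mathcal E$.

\subsubsection{Conclusion}
By (\ref{heavy}) and the estimate for the light terms,
\begin{equation*}
\bigl|\,\|V_{\rm light}+V_{\rm heavy}\|^2-\|V_{\rm light}\|^2\,\bigr|\le\delta\|V_{\rm light}\|^2+2\delta^{-1}\|V_{\rm heavy}\|^2\ll\mathcal E .
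\end{equation*}
The remaining contributions to $\|V(a)\|^2$ are (\ref{exc}) and the exceptional pairs $x=x'$, which are evaluated by (\ref{amp}). This proves (\ref{goal}).

It remains to restore the true Doppler factor. A time $t$ in segment $b$ satisfies $|t/n-b/W'|\le1/W'$. Let $B$ be multiplication by $W(t/n-b/W')$ on the segments, so that $\|B\|\le W/W'\le\delta$. Expanding the exponential gives
\begin{equation*}
\Phi a=\sum_{j\ge0}\frac{(2\pi iB)^j}{j!}\,V(a^{(j)}),\qquad a^{(j)}_{x,w}=(w/W)^ja_{x,w}.
\end{equation*}
The norms of $a^{(j)}$ do not exceed those of $a$. So (\ref{goal}) yields $\|\Phi a-V(a)\|\ll\delta(\|a\|_2^2+\mathcal E)^{1/2}$, and therefore $\|\Phi a\|^2=\|a\|_2^2+O(\mathcal E)$. Since $\delta\le\beta\le n^{-2\varepsilon}$, the theorem follows.

\section{The oscillator signals}\label{osc}

We now prove Theorem \ref{spark}. The first step is the reduction modulo $p$ familiar from Chebotarev's theorem on minors of the Fourier matrix, see \cite{Ta}. The second counts the zeros of an auxiliary determinant, in the spirit of Stepanov's method.

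\subsection{Reduction modulo $p$}

A split oscillator signal is, up to a scalar, the image of a nontrivial multiplicative character $\chi$, with $\chi(0)=0$, under an operator of the Weil representation \cite{GHS}. Conjugation by such an operator permutes the $\Ms_w\Ls_\tau$ up to scalars. Put $\zeta=\e(1/p)$. It thus suffices to exclude a nontrivial relation among $k\le(p/30)^{2/3}$ functions $\zeta^{wt}\chi(t+\tau)$. After a translation, $\tau=0$ does not occur. Let $k_\tau$ be the number of these functions with a given $\tau$.

We may take the coefficients in the cyclotomic field of order $p(p-1)$. If $\chi$ has order $o$, then for any $b$ prime to $o$ there is a prime $\mathfrak p$ above $p$ with $\chi(t)\equiv t^{E}\pmod{\mathfrak p}$, where $E=b(p-1)/o$. Choose $b$ with $\frac16\le b/o\le\frac12$. One may take $b=1$ if $o\le6$, and otherwise one of $(o-1)/2$, $o/2-1$, $o/2-2$.

For each $\tau$, replace its $k_\tau$ functions $\zeta^{wt}$, $0\le t<p$, by the divided differences of $z\mapsto z^t$ of orders $j<k_\tau$ at the nodes $\zeta^w$. These span the same space. They are complete symmetric polynomials in the nodes, so they are integral and congruent to $\binom tj$ modulo $\mathfrak p$. Scale the relation so that its coefficients in this basis are $\mathfrak p$-integral and one is a unit, and reduce modulo $\mathfrak p$. Since $E+k<p$, we obtain an identity in $\F_p[t]$,
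\begin{equation*}
\sum_\tau\sum_{j<k_\tau}c_{\tau,j}(t+\tau)^{E+j}=0,
\end{equation*}
in which not all $c_{\tau,j}$ vanish. Keep only the $\tau$ with some nonzero $c_{\tau,j}$, and let $k'\le k$ be their number.

\subsection{The determinant}

The coefficient of $t^{E-x}$ gives
\begin{equation*}
\sum_\tau R_\tau(x)\tau^x=0\quad(0\le x\le E),\qquad
R_\tau(X)=\sum_{j<k_\tau}\frac{c_{\tau,j}(E+j)!\,\tau^j}{(X+1)\cdots(X+j)}\ne0 .
\end{equation*}
Hence $\Delta(X)=\det\bigl(R_\tau(X+i)\tau^i\bigr)_{0\le i<k',\,\tau}$ vanishes at $X=0,\dots,E-k'+1$. This rational function is regular at infinity. It is nonzero, because its leading coefficient there is a nonzero multiple of a Vandermonde determinant.

The entries have simple poles, and only at points $X=-y$ with $0<y<2k$. The order of the pole of $\Delta$ at $-y$ is at most the rank of the matrix of residues. The $(i,\tau)$ entry of that matrix vanishes unless $0<y-i<k_\tau$. At most $\sqrt k$ columns have $k_\tau>\sqrt k$, and the other columns are supported on a common set of at most $\sqrt k$ rows. So the rank is at most $2\sqrt k$.

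Thus $\Delta$ has at most $4k^{3/2}$ poles, and hence at most that many zeros. It follows that $p/6<E+2\le5k^{3/2}$, contrary to $k\le(p/30)^{2/3}$.

\appendices

\section{Proofs of technical statements}\label{tech}

\subsection{Proof of Lemma \ref{jets}}

There are more than $r^{(1-\theta/2)(\nu+1)}\ge\sum_s|X_s|$ monomials in $X,U_0,\dots,U_{\nu-1}$ with all exponents at most $r^{1-\theta/2}$. So some nonzero combination $H_0$ of them vanishes at all $(s,u)$ with $u\in X_s$. Write $H[f]=H(X,f,\dots,f^{(\nu-1)})$. The degree of $H_0[f]$ is at most $\kappa\nu r^{1-\theta/2}<r$. Hence $H_0[f]=0$ for every $f$ violating the conclusion.

Let $H_{i+1}$ be the derivative of $H_i$ with respect to the last variable $U_j$ occurring in it. All exponents are less than $r$, so the $H_i$ are nonzero, and after fewer than $r$ steps only $X$ occurs. If $H_0[f]=0$, there are therefore $i$ and $s\in\F_r$ with $H_i[f]=0$ and $H_{i+1}[f](s)\ne0$. Repeated differentiation of the identity $H_i[f]=0$ determines all higher derivatives of $f$ at $s$ from $\jet_\nu(f,s)$. Since $\deg f<r$, the triple $(i,s,\jet_\nu(f,s))$ determines $f$. There are at most $r^{\nu+2}$ triples.

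\subsection{Proof of Lemma \ref{freq}}

A \emph{grid} is a sequence of labels $x_1,\dots,x_R,x'_1,\dots,x'_R$ whose $R^2$ differences $x_i-x'_{i'}$ are distinct and nonzero. Put $N_0=m^{\lambda^5}$, $\rho=\lceil5\lambda^2\log_2q\rceil$ and $H=\rho R^2$, so that $HR^2\le q$.

Choose the frequencies independently and uniformly from $(3N_0)^{-1}\Z/\Z$. For a fixed grid and a fixed $j$, the vector $S=(S_j(x_i-x'_{i'}))\in\C^{R^2}$ is a normalized sum of $q$ independent centered vectors, each of length $R$ and with identity covariance. Bernstein's inequality gives $\E|\ip Sz|^{2H}\le(CH)^H\|z\|^{2H}$. Averaging over a standard complex Gaussian vector $z$, we get
\begin{equation*}
H!\,\E\|S\|^{2H}\le(CH)^H(R^2+H)^H ,
\end{equation*}
and so $\E\|S\|^{2H}\le(CH)^H$. By the inequality of arithmetic and geometric means,
\begin{equation*}
\E\prod_{i,i'}\bigl(1+|S_j(x_i-x'_{i'})|^2\bigr)^\rho\le\E\bigl(1+\|S\|^2/R^2\bigr)^H\le(C_1\rho)^H
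\end{equation*}
with $C_1$ absolute. Now choose the frequencies for $j=1,\dots,J$ in turn, each time minimizing by exhaustive search the sum over all grids of the product of these quantities so far. We obtain
\begin{equation*}
\sum_{\text{grids}}\prod_{i,i'}\Lambda(x_i-x'_{i'})^\rho\le N_0^{2R}(C_1\rho)^{HJ}<(2C_1\rho)^{HJ}.
\end{equation*}
Call $(x,x')$ an \emph{edge} if $\Lambda(x-x')>(2C_1\rho)^J$. Then no grid has all its pairs $(x_i,x'_{i'})$ as edges.

We continue with the counting argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. Suppose that $\|\mu\|_1\le1$ and $\|\mu\|_\infty\le m^{-R}$, and let $\varrho$ be the $\mu\times\mu$ measure of the edges. The measure of the common neighborhood of $x_1,\dots,x_R$, integrated against $\mu^{\otimes R}$, is at least $\varrho^R$ by H\"older's inequality. Tuples with a repetition contribute at most $R^2m^{-R}$. So some $R$ distinct labels have at least $m^R\varrho^R-R^2$ common neighbors. If this number exceeded $R^3+R$, we could complete a grid of edges greedily. Hence $\varrho\le(3R^3)^{1/R}/m\le2/m$. As $\Lambda\le(q+1)^J$, the left side of (\ref{avg}) is at most $(2C_1\rho)^J+1\le\frac12\lambda^{2.1J}$.

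For general $\mu$, normalize $\|\mu\|_1=1$ and split off the at most $m^R$ values exceeding $m^{-R}$. On this part the quadratic form is at most $(q+1)^Jm^R\|\mu\|_2^2$. The function $\Lambda$ is positive definite, so the form at $\mu$ is at most twice the sum of its values at the two parts. This gives (\ref{avg}).

\subsection{Proof of Lemma \ref{cert}}

On $(\C^q)^{\otimes R}$ put $\mathsf K_{k,k'}=R^{-1}\sum_{i\le R}E^{(i)}_{k,k'}$, where $E^{(i)}_{k,k'}$ is the matrix unit acting on the $i$th factor. These matrices have nonnegative entries, and $\mathsf K_{k,k'}^*=\mathsf K_{k',k}$. The sum $\sum_{k,k'}E^{(i)}_{k,k'}E^{(i')}_{k',k}$ is $q$ times the identity if $i=i'$, and it swaps two factors otherwise. Hence
\begin{equation}\label{var}
\Bigl\|\sum_{k,k'}\mathsf K_{k,k'}\mathsf K_{k,k'}^*\Bigr\|=\Bigl\|\sum_{k,k'}\mathsf K_{k,k'}^*\mathsf K_{k,k'}\Bigr\|\le\frac qR+1\le\frac{2q}R .
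\end{equation}
A coordinate of $\C^m$ is a sequence $\mathbf k$ of $J$ pairs. Let $\mathsf K_{\mathbf k}$ be the corresponding tensor product, and put $\mathsf K(u)=\sum_{\mathbf k}u_{\mathbf k}\mathsf K_{\mathbf k}$. The unit vector $\Omega=\bigotimes_j\omega_j(\ell)^{\otimes R}$ satisfies $\ip{\mathsf K(u)\Omega}\Omega=\ip u{\phi(\ell)}$. So the first assertion holds with
\begin{equation*}
\Gamma_v=\tr\bigl(\mathsf K(u)\mathsf K(u)^*\bigr)^h,\qquad u=(Z_1\otimes\dots\otimes Z_G)^*v .
\end{equation*}

Expand $\E\,\Gamma_v$ and replace the entries of $v$ by their absolute values. Each trace that occurs is a product over the groups of nonnegative traces. The expectation of a product of $2h$ entries of $Z_g$ is at most $d^{-h}$ times the number of pairings of the $2h$ factors in which paired entries have the same row and the same column.

Fix one pairing for each $g$. The sum over the row indices involves only the $2h$ copies of $|v|$, and every index occurs in exactly two different copies. By repeated use of Cauchy--Schwarz this sum is at most $\|v\|^{2h}=1$. The sum over the column indices factors over $g$. Summed over the pairings, the $g$th factor is $\E\tr(XX^*)^h$ by Wick's formula, where $X$ is the Gaussian series formed from the tensor products of $J/G$ matrices $\mathsf K_{k,k'}$. The noncommutative Khintchine inequality and (\ref{var}) now give
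\begin{equation*}
\E\,\Gamma_v\le m^{-h}\,q^{RJ}(2h)^{Gh}(2q/R)^{Jh}.
\end{equation*}
Since $q^J=m^{1/2}$ and $R/h=\eta$, the lemma follows.

\subsection{Proof of Lemma \ref{tables}}

First let all the signs in the tables be independent and uniform. There are at most $m^{\lambda^6}$ conditions. We show that each fails with probability less than $m^{-\lambda^7}$, by Markov's inequality for a moment of order at most $\lambda^C$. For (a) use the noncommutative Khintchine inequality. For (b), (c) and (d), Bonami's inequality reduces the task to second moments.

The mean in (b) has second moment $1/|Y_g|$. For unit vectors $u,u'$ and independent scramblers $Z,Z'$ we have
\begin{equation*}
\E|\ip{Zu}{Z'u'}|^2=1/d,\qquad\E\ip{Zu}{Zu'}=\ip u{u'},\qquad\E|\ip{Zu}{Zu'}-\ip u{u'}|^2\le3/d .
\end{equation*}
So every $\|Z_g\phi_g(\ell)\|^2$ is within $d^{-1/4}$ of $1$ with the required probability, which gives (c).

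In (d), the signs $\sigma$ make the terms for different seeds orthogonal. For all but $O(1)$ seeds we have $y_0(\ell,s)\ne y_0(\ell',s)$. The $2G$ scramblers involved are then independent, and $\E|\ip{Z(\ell,s)\phi(\ell)}{Z(\ell',s)\phi(\ell')}|^2=1/m$. For the other seeds this expectation is at most
\begin{equation*}
\prod_g\bigl(3/d+|\ip{\phi_g(\ell)}{\phi_g(\ell')}|^2\bigr)\ll\Lambda(\ell-\ell')^2/m .
\end{equation*}
Thus the second moment in (d) is $O\bigl((Lm)^{-1}(1+L^{-1}\Lambda(\ell-\ell')^2)\bigr)$, as needed.

These estimates use only $\lambda^C$-wise independence of at most $m^{\lambda^6}$ signs. There is an explicit sample space of size $m^{\lambda^C}$ with this independence \cite{ABI}. We search it and check the conditions directly.

\subsection{Proof of Proposition \ref{thin}}

Choose positive integers $n_1,\dots,n_{q_1}\le Pq_1^{2P}+1$ greedily, so that two sums of at most $P$ of them, with repetition allowed, are equal only if their terms agree. Put $b=q_1^{3P}$. For each of the $I$ pairs $(i,j)$ with $1\le i\le\nu$ and $0\le j<J_1$, put
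\begin{equation*}
z_{i,j,k}(u)=\e(b^jn_ku_i/r),\qquad\omega_{i,j}(u)=q_1^{-1/2}\bigl(z_{i,j,k}(u)\bigr)_{k\le q_1}.
\end{equation*}
Let $\xi(u)=\bigotimes_{i,j}\omega_{i,j}(u)^{\otimes2}$. This vector lies in a product of symmetric squares, of dimension $d_1=(q_1(q_1+1)/2)^I$. We have $|\ip{\xi(u)}{\xi(u')}|=q_1^{-I}U(u-u')$, where $q_1^{-I}\le0.71^Id_1^{-1/2}$ and
\begin{equation*}
U=\prod_{i,j}\Bigl(1+q_1^{-1}\sum_{k\ne k'}z_{i,j,k}\overline{z_{i,j,k'}}\Bigr).
\end{equation*}
Let $\mathcal B$ be the family of products over $(i,j)$ of one of the functions $1$ and $q_1^{-1/2}z_{i,j,k}\overline{z_{i,j,k'}}$, $k\ne k'$. Then
\begin{equation*}
\sum_{u,u'}\mu(u)\mu(u')U(u-u')=\sum_{f\in\mathcal B}\Bigl|\sum_u\mu(u)f(u)\Bigr|^2=\sup_F\Bigl|\sum_u\mu(u)F(u)\Bigr|^2,
\end{equation*}
where $F$ runs over the combinations of $\mathcal B$ whose coefficients have $\ell^2$ norm $1$.

We claim that $\|F\|_P\le1.02^I$ for the uniform measure on $\F_r^\nu$. In the expansion of $|F|^P$, the frequency in $u_i$ is $\sum_jb^jN_j$, where $N_j$ is a difference of two sums of at most $P$ of the $n_k$. Since $|N_j|<b/2$ and $b^{J_1}\le r$, the frequency vanishes modulo $r$ only if all $N_j=0$. So $\|F\|_P$ is unchanged when the $z_{i,j,k}$ are replaced by independent uniform points of the unit circle. For a single pair $(i,j)$, multiply the $z_k$ by random signs and apply Bonami's inequality to get
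\begin{equation*}
\Bigl\|c_0+q_1^{-1/2}\sum_{k\ne k'}c_{k,k'}z_k\overline{z_{k'}}\Bigr\|_P\le(1+2Pq_1^{-1/2})\|c\|_2=1.02\,\|c\|_2 .
\end{equation*}
Since $P\ge2$, Minkowski's inequality shows that such bounds multiply under tensor products. This proves the claim.

By H\"older's inequality, $|\sum_u\mu(u)F(u)|\le Mr^{\theta\nu/P}\|F\|_P$. Finally, $r^{2\theta\nu/P}\le q_1^{8\theta I}=e^{0.04I}$, and $0.71\cdot1.02^2\cdot e^{0.04}<0.8$.

\section{Construction of the system}\label{algo}

\begin{enumerate}
\item Given $n,A,\gamma,T,W$, fix $\lambda,P,J$ as in Section \ref{system}.
\item Find the frequencies of Lemma \ref{freq} by $J$ exhaustive searches.
\item Compute the strings $y_g(\ell,s)$, and search a sample space of limited independence for the tables of Lemma \ref{tables}. This gives $\psi$.
\item Choose the integers $n_k$ and the prime $r$. This gives $\xi$ and $\Psi$.
\item Choose $Q$ and the polynomials $g_i$, and place the vectors $\Psi(iQ^2+t_{i,j})$ in their cells. If $W>T$, do this for the transposed zone and apply the Fourier transform.
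\end{enumerate}

\begin{remark}[Running time]
Each search and each check ranges over at most $n^{\lambda^C}$ items, and the inequalities to be checked have enough slack for approximate arithmetic. The total time is $n^{(A/\gamma)^C}$, times a polynomial in the number of digits required.
\end{remark}

\end{document}
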